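\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title[The local limit theorem with drift]{The local limit theorem for random walks with drift on Lie groups of polynomial growth}
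\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A local limit theorem is obtained for aperiodic random walks with arbitrary drift on any connected Lie group of polynomial growth. No density, Cram\'er condition or spectral gap is assumed. A second moment suffices for the theorem in $L^1$. The uniform theorem holds under a moment of order $2+\kappa$, where $\kappa$ is an algebraic invariant of the group and the drift which vanishes for centered walks. Nilpotent examples of step four show that the number of moments must grow linearly with $\kappa$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group of polynomial volume growth. Examples are the nilpotent groups, the groups of Euclidean motions and the solvable groups of type R. Alexopoulos \cite{A02} found the pointwise behavior of the convolution powers of a centered, continuous, compactly supported density on $G$. Hough \cite{H19} proved a local limit theorem without a density when $G$ is simply connected and nilpotent, for centered measures satisfying Cram\'er's condition. He raised the problem of treating general measures on all groups of polynomial growth. B\'enard and Breuillard \cite{BB2} have since removed both hypotheses on the measure in the nilpotent case. This article solves the problem for connected Lie groups and aperiodic measures with any drift.

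A Borel probability measure $\mu$ on $G$ is \emph{aperiodic} if its support lies neither in a proper closed subgroup nor in a coset of a proper closed normal subgroup. Finite support is allowed. Moments are taken with respect to a left invariant Riemannian distance.

The main term is constructed in Section \ref{structure_section}. The group $G$ acts transitively, with compact stabilizers, on a simply connected nilpotent group $N$. Let $\pi:G\to N$ be the orbit map. The drift of $\mu$ is a vector $X$ in the Lie algebra $\fn$ of $N$. It determines dilations $\Delta_r$ of $N$, of determinant $r^D$. The central limit theorem provides a Schwartz density $p$ on $N$, and
\begin{equation}\label{main_term}
 p_n(g)=n^{-\frac D2}\,p\left(\Delta_{1/\sqrt n}\left(\pi(g)e^{-nX}\right)\right)
\end{equation}
is a probability density on $G$. Let $D_0$ be the exponent obtained in place of $D$ from the graded algebra $\gr\fn$ of the lower central series, and set
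\begin{equation}
 \kappa=D-D_0 .
\end{equation}
Finally, $\Omega_n(R)\subset G$, defined in (\ref{bulk}), is the $R$-fold dilate of the region which the walk typically visits in time $n$.

\begin{theorem}\label{main_theorem}
Let $G$ be a connected Lie group of polynomial growth and let $\mu$ be an aperiodic probability measure on $G$ with a finite second moment. Let $f\in C_c(G)$ and $R\geq1$.
\begin{enumerate}
\item[i.] As $n\to\infty$, uniformly in $x\in\Omega_n(R)$,
\begin{equation}
 \left\|\mu^{*n}*\delta_x*f-p_n*\delta_x*f\right\|_1\to0 .
\end{equation}
\item[ii.] If $\mu$ has a finite moment of order $2+\kappa$, then
\begin{equation}\label{llt}
 \int_G f(gzh)\,d\mu^{*n}(z)=\int_G f(gzh)\,p_n(z)\,dz+o\left(n^{-\frac D2}\right),
\end{equation}
uniformly over pairs $g,h\in G$ of which at least one lies in $\Omega_n(R)$.
\end{enumerate}
\end{theorem}

In particular (\ref{llt}) is uniform over all left translates of $f$, and over all right translates. On $\R^d$ it is Stone's theorem \cite{S65} for finite variance. Always $0\leq\kappa\leq D/2$. One has $\kappa=0$ if the walk is centered, if $N$ is a Carnot group, or if $N$ has step at most three, and in these cases a second moment suffices. On nilpotent groups, \cite{BB2} requires a moment of order greater than $2+D$. As in that paper, the proof uses only moments of the homogeneous norm adapted to the drift.

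A second moment does not suffice in general, and neither does any fixed number of moments.

\begin{theorem}\label{example_theorem}
Let $q\geq2$ and let $k>10q$ be an integer. There are a simply connected nilpotent Lie group $G$ of step four and an aperiodic probability measure $\mu$ on $G$, with a finite moment of order $q$ and with $\kappa=k$, such that for every compact neighborhood $Q$ of the identity
\begin{equation}
 \limsup_{n\to\infty}\ n^{\frac D2}\sup_{g\in G}\mu^{*n}(gQ)=\infty .
\end{equation}
\end{theorem}

Thus the dependence on $\kappa$ in Theorem \ref{main_theorem} is optimal up to a constant factor.

\subsection{Discussion of method, and open questions}
The proofs in \cite{DH21}, \cite{H19} and \cite{BB2} bound a characteristic function by permuting the increments of the walk. They use that the product is a polynomial of bounded degree in the increments. Here the support of $\mu$ may generate a free group, and no Fourier transform is taken.

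Instead, the smoothed law of the walk is regarded as a function on $G\times\Z$, and the object of study is the group of left translations which almost fix it in $L^2$. An energy inequality shows that this group contains typical segments of the walk. By the central limit theorem, applied at each scale, it is then dense in a large box. The main difficulty is to pass from density to invariance, because the function is smooth on the right, while the translations act on the left. This is done by an induction along the lower central series, which starts from a Solovay--Kitaev argument \cite{K97} on the term where the series becomes stationary. After a very long jump the induction is not available and only the bound $n^{-D_0/2}$ survives. This accounts for $\kappa$.

Several ingredients are borrowed. Measuring regularity by $L^2$ norms of differences, and propagating it through commutators, goes back to H\"ormander \cite{Ho67}. Decay is deduced from regularity by the method of Nash \cite{N58}, see also \cite{VSC92}. Varj\'u \cite{V15} combined the central limit theorem with almost invariant vectors and estimates of Solovay--Kitaev type for Euclidean isometries. The filtration attached to the drift is due to B\'enard and Breuillard \cite{BB1}.

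No rate is obtained here. On nilpotent groups \cite{H19} and \cite{BB2} give rates under further hypotheses, and allow a wider range of two-sided translations. It would be of interest to find the exact moment required for a given group and drift, and to treat disconnected groups.

\subsection{Historical review}
The compact case is due to Kawada and It\^o \cite{KI40}. Kazhdan \cite{Ka65} and Guivarc'h \cite{G76} proved ratio limit theorems for motions of the plane. Varj\'u \cite{V15} proved the local limit theorem for the orbit of a point under random isometries of $\R^d$. He assumes a non-degeneracy condition on the orbit and, in general, $d^2+3d+1$ moments.

On the Heisenberg group the centered local theorem is due to Breuillard \cite{B05} and to Diaconis and Hough \cite{DH21}. Raugi \cite{R79} studied the central limit theorem on groups of type R. For nilpotent groups, the normalization which gives a non-degenerate limit in the presence of a drift was found in \cite{BB1}. Recently Brieussel, Tessera and Zheng \cite{BTZ26} carried this normalization over to groups of polynomial growth and proved concentration inequalities for compactly supported walks.

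\section*{Notation and conventions}
By \cite{KI40}, $G$ may be assumed non-compact. It is unimodular. Its Lie algebra is $\fg$, its universal cover is $\tG$, and $G=\tG/\Lambda$. The lower central series of $\tG$ is $G_1=\tG$, $G_{i+1}=[\tG,G_i]$. These are closed connected subgroups, with Lie algebras $\fg_i$, and $G_\infty$ is their common value for large $i$. Commutators are $[g,h]=ghg^{-1}h^{-1}$. Distances are left invariant. A simply connected nilpotent group is identified with its Lie algebra when convenient.

Left translation is $\delta_g*f(x)=f(g^{-1}x)$. The images of $\mu$ and $f$ under inversion are $\check\mu$ and $\check f$. The increments $g_1,g_2,\dots$ are independent with law $\mu$, and $\Pi_n=g_1\cdots g_n$. Write
\begin{equation}
 G'=G\times\Z,\qquad \mu'=\mu\otimes\delta_1,\qquad \gamma_n=(\Pi_n,n),
\end{equation}
and identify $G$ with $G\times\{0\}$. The support of $\mu'$ generates a dense subgroup of $G'$. Indeed, the closure of this subgroup meets $G$ in a closed subgroup which is normalized by $\supp\mu$, and of which one coset contains $\supp\mu$.

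The letters $c,C$ and the constants implied by $\ll$ may depend on $G$, $\mu$ and the other fixed data, and may change from line to line.

\section{Lie groups of polynomial growth}\label{structure_section}

\subsection{The nilshadow}
The following construction is standard, see \cite[Chapter III]{DER03} and \cite{B14}. Let $\fg=\fr\rtimes\fs$ be a Levi decomposition. By polynomial growth each $\ad v$ has purely imaginary spectrum, and the Levi subgroup $S$ of $\tG$ is compact. The nilradical has a complement in $\fr$, centralized by $\fs$, with the following property. For $v$ in the complement, the semisimple parts $\partial(v)$ of $\ad v$ are commuting derivations, depend linearly on $v$, and annihilate the complement. Extend $\partial$ by zero on the nilradical. The closure $\T$ of $\exp\partial(\fr)$ is a torus of automorphisms of $\tG$, and
\begin{equation}
 L:=\tG\rtimes\T=U\rtimes M,\qquad M=S\times\T ,
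\end{equation}
where $U$ is simply connected and nilpotent, with Lie algebra $\fu=\{v-\partial(v):v\in\fr\}$. Let $U^M$ be the group of fixed points of $M$ in $U$, and put
\begin{equation}
 H=U^M\times\T,\qquad \fq_i=\fg_i\cap\fu .
\end{equation}

\begin{lemma}\label{structure_lemma}
The following hold.
\begin{enumerate}
\item[i.] $\Ad(L)$ lies in the linear span of $\Ad(\tG)$ in $\operatorname{End}(\fl)$. Also $[\fl,\fl]=\fg_2$, $[\fl,\fg_i]=\fg_{i+1}$, and $G_i=\exp(\fq_i)\rtimes S$ for $i\geq2$.
\item[ii.] $[\fm,\fu]\subset\fq_\infty$ and $L=G_\infty H$.
\item[iii.] There is a connected subgroup $U_0$ of $U$, central in $L$, with the following property. If $N=U/U_0$ and $K$ is the image of $M$ in $\operatorname{Aut}(N)$, then $\Lambda$ is a cocompact subgroup of the kernel of $L\to N\rtimes K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v$ in the complement, $v=(v-\partial(v))+\partial(v)$ gives the Jordan decomposition of $\ad v$ on $\fl$. Thus $\ad\partial(v)$ is a polynomial in $\ad v$ without constant term. Hence $\ad\fl$ lies in the associative algebra without unit generated by $\ad\fg$. Together with $\fs\subset\fg_i\subset\fu+\fs$ for $i\geq2$, this gives (i).

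Since $M$ is compact and connected, $\fu=\fu^M\oplus[\fm,\fu]$ and $[\fm,[\fm,\fu]]=[\fm,\fu]$. This gives (ii).

The identity component of the center of $\tG$ is a vector group on which $\T$ acts trivially. For $\lambda\in\Lambda$, the map $t\mapsto t(\lambda)\lambda^{-1}$ is a homomorphism from $\T$ to this group, so it is trivial. Thus $\Lambda$ is central in $L$. Write $\lambda=yk$ with $y\in U$, $k\in M$. On $\fu$ the operator $\Ad k=\Ad y^{-1}$ is semisimple and unipotent, hence trivial, and $y$ is central in $L$. Take $U_0$ to be the span of these $y$.
\end{proof}

Write the resulting proper homomorphism $G\to N\rtimes K$ as $g\mapsto(\pi(g),\theta(g))$, so that
\begin{equation}\label{cocycle}
 \pi(gh)=\pi(g)\cdot\theta(g)\pi(h).
\end{equation}
The map $\pi$ is onto, since $L=\tG\T$, and $\theta(G)$ is dense in $K$. Haar measure on $G$ is normalized so that its image under $\pi$ is Lebesgue measure.

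\subsection{The drift}
Let $\fn_i$ be the lower central series of $\fn$, and let $E_i=\fn_i/\fn_{i+1}$. Write $E_1=E_1^K\oplus E_1^\perp$, the sum of the fixed vectors and their invariant complement. Conjugating $M$ by $\exp v\in U$ adds $(\theta(g)-1)v$ to the image of $\pi(g)$ in $E_1$, and $\int\theta\,d\mu-1$ is invertible on $E_1^\perp$. Thus, as in \cite{V15} and \cite{BTZ26}, $M$ may be chosen so that the mean $\bar X$ of this image lies in $E_1^K$.

Give weight 1 to the elements of $\fn$, and weight 2 to a lift of $\bar X$. Let $\fn^{(1)}=\fn$, and for $w\geq2$ let $\fn^{(w)}$ be the span of the brackets of length at least two and weight at least $w$. This is the filtration of \cite{BB1}, and it depends only on $\bar X$. Put
\begin{equation}
 D=\sum_{w\geq1}\dim\fn^{(w)} .
\end{equation}
The number $D_0$ is defined in the same way from $\gr\fn=\bigoplus E_i$ and $\bar X$. The space $(\gr\fn)^{(w)}$ is contained in the graded space of $\fn^{(w)}$, so $\kappa\geq0$. The two agree if $\bar X=0$, if $\fn\cong\gr\fn$, or if the step is at most three. Since weight is at most twice length, $D\leq2D_0$.

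Choose $K$-invariant spaces $\fa_w$ with $\fn^{(w)}=\fa_w\oplus\fn^{(w+1)}$, and let $X\in\fa_1$ be the lift of $\bar X$. Let $N'=N\times\R$ and $\chi=(X,1)$. Write $z\in N'$ as $\sum z^{(w)}$, where $z^{(2)}\in\fa_2\oplus\R\chi$ and $z^{(w)}\in\fa_w$ otherwise. Using a $K$-invariant Euclidean norm, set
\begin{equation}
 \Delta_rz=\sum_w r^wz^{(w)},\qquad \|z\|=\max_w\big|z^{(w)}\big|^{\frac1w}.
\end{equation}
As $r\to\infty$ the polynomial group laws $\Delta_{1/r}(\Delta_rz\cdot\Delta_rz')$ converge to that of a graded group $N'_\infty$. The subspace $N$ becomes a subgroup $N_\infty$.

Extend $\pi$ and $\theta$ to $G'$ by $\pi(g,t)=(\pi(g),t)$, $\theta(g,t)=\theta(g)$, and put $|\gamma|=\|\pi(\gamma)\|$. By the Baker--Campbell--Hausdorff formula, $|(g,1)|\ll1+d(e,g)$ and
\begin{equation}\label{triangle}
 |\gamma^{-1}|=|\gamma|,\qquad |\sigma_1\cdots\sigma_l|\ll l^C\big(1+\max_i|\sigma_i|\big).
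\end{equation}
Here the general case follows from $l=2$ by repeated halving. Define
\begin{equation}\label{bulk}
 \Omega_n(R)=\left\{g\in G:\ |(g,t)|\leq R\sqrt n\ \text{ for some }t\in\Z\right\}.
\end{equation}

A different choice of $M$ multiplies $\pi$ on the right by a bounded function. Neither this nor a change of the $\fa_w$ alters $1+|\gamma|$ by more than a bounded factor. The drift of $\check\mu$ is $-\bar X$. Hence, after reversing time, the upper bounds proved below for $\mu$ apply to $\check\mu$ with the same $|\cdot|$, $D$ and $D_0$.

\subsection{The central limit theorem}

\begin{lemma}\label{clt_lemma}
The process $\Delta_{1/\sqrt n}\pi(\gamma_{\lfloor nt\rfloor})$ converges in law to a diffusion $Z_t$ on $N'_\infty$ whose law is $K$-invariant. Jointly with this at $t=1$, $\theta(\gamma_n)$ converges to an independent Haar distributed element of $K$. The variable $Z_1\exp(-\chi)\in N_\infty$ has a Schwartz density $p$.
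\end{lemma}

\begin{proof}
Let $\eta=\pi(g_1,1)$. Then $\E\eta^{(1)}=0$ and $\E\|\eta\|^2<\infty$. By (\ref{cocycle}), the rescaled pair $(\pi,\theta)$ is a Markov chain with transition operator
\begin{equation}
 P_nF(z,k)=\E F\big(z\cdot\Delta_{1/\sqrt n}k\eta,\ k\theta(g_1)\big),
\end{equation}
the product being the rescaled one. For $F\in C_c^\infty(N')$, Taylor's formula on the event $\|\eta\|\leq\sqrt n$ gives, uniformly in $(z,k)$,
\begin{equation}
 n(P_n-1)F\to\cL_kF:=\E\left[\tfrac12\big(k\eta^{(1)}\big)^2+k\eta^{(2)}\right]F ,
\end{equation}
where vectors act as left invariant vector fields on $N'_\infty$. Indeed, the Taylor remainder and the complementary event contribute $O(\E\min(\|\eta\|^2,\|\eta\|^3/\sqrt n))=o(1)$.

Let $\cL=\int_K\cL_k\,dk$. Then $\cL_kF-\cL F$ is a finite sum of terms $a(k)F_1(z)$, with $a$ a matrix coefficient of $K$ of mean zero. Since $\theta(\supp\mu)$ generates a dense subgroup, $a(k)=a'(k)-\E a'(k\theta(g_1))$ for another matrix coefficient $a'$. Adding the terms $n^{-1}a'F_1$ to $F$ gives functions $F_n\to F$ with $n(P_n-1)F_n\to\cL F$ uniformly. The space $C_c^\infty$ is a core for $\cL$, because the diffusion semigroup preserves the Schwartz space. Convergence of generators on a core in this sense implies convergence of the processes \cite[Theorems 1.6.5 and 4.2.12]{EK86}. The operator $\cL$ is $K$-invariant.

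For fixed $l$, the last $l$ increments have a vanishing effect on the rescaled position. They multiply $\theta$ by an independent element, whose law tends to Haar measure as $l\to\infty$ by \cite{KI40}. This gives the joint convergence.

The kernel $E$ of the covariance in $\cL$ is a $K$-invariant subspace of $\fa_1\cong E_1$. Viewed as a quotient of $N'/\exp(\R\chi)\exp(\fn_2)$, it carries a transitive action of $G'$ in which $\supp\mu'$ fixes the origin. By aperiodicity $E=0$. Thus $\cL=\frac12\sum Y_j^2+B+\chi$, with $(Y_j)$ a basis of $\fa_1$ and $B\in\fa_2$. For a walk on $N$ with a second moment, drift $X$ and non-degenerate covariance, \cite[Theorem 1.1 and \S1.1]{BB1} states that $\Delta_{1/\sqrt n}(\Pi_ne^{-nX})$ converges to a law with a Schwartz density. Choose such a walk with the covariance of $\cL$ and with mean $B$ in $\fa_2$. The argument above, with trivial $K$, identifies its limit with $Z_1\exp(-\chi)$.
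\end{proof}

This defines the density in (\ref{main_term}). Let $\omega_n=\max_{j\leq k\leq n}|\gamma_j^{-1}\gamma_k|$ be the largest size of a product of consecutive increments.

\begin{lemma}\label{tail_lemma}
The sequence $\omega_n/\sqrt n$ is tight, and for $W\geq1$,
\begin{equation}
 \Prob\left(\omega_n>W\sqrt n,\ \max_{i\leq n}|(g_i,1)|\leq\sqrt n\right)\ll\exp(-W^c).
\end{equation}
\end{lemma}

\begin{proof}
Tightness follows from Lemma \ref{clt_lemma} and (\ref{triangle}). Choose $W_0$ with $\Prob(\omega_n>W_0\sqrt n)\leq\frac12$ for all $n$. Restart the walk each time that its size exceeds $W_0\sqrt n$. The probability of $l$ restarts by time $n$ is at most $2^{-l}$. If there are fewer, and no increment exceeds $\sqrt n$, then $\omega_n\ll l^C\sqrt n$ by (\ref{triangle}).
\end{proof}

\begin{lemma}\label{smoothing_lemma}
There are probability densities $b_n\in C_c(G)$, supported where $|g|=o(\sqrt n)$, such that uniformly for $n/4\leq k\leq n$,
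\begin{equation}
 \|b_n*\mu^{*k}-p_k\|_1+\|\mu^{*k}*b_n-p_k\|_1+n^{\frac D2}\|\mu^{*k}*b_n-p_k\|_\infty\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta\in C_c(N)$ be a $K$-invariant probability density. Put $\beta_t=t^{-D/2}\beta\circ\Delta_{1/\sqrt t}$ and $b=\beta_{\epsilon k}\circ\pi$. For $y\in G$ let $z=\Delta_{1/\sqrt k}\pi(y,k)$, and let $Z=\Delta_{1/\sqrt k}\pi(\gamma_k)$. By (\ref{cocycle}), in the rescaled product,
\begin{align}
 k^{\frac D2}\mu^{*k}*b(y)&=\E\beta_\epsilon(Z^{-1}z),\\
 \notag k^{\frac D2}b*\mu^{*k}(y)&=\E\beta_\epsilon\left(z\cdot\theta(y)\theta(\gamma_k)^{-1}Z^{-1}\right).
\end{align}
By Lemma \ref{clt_lemma} these differ by $o(1)$ from $\E\beta_\epsilon(Z_1^{-1}z)$ and $\E\beta_\epsilon(zZ_1^{-1})$. Likewise $k^{D/2}p_k(y)$ differs by $o(1)$ from the density of $Z_1$ on $N_\infty\exp\chi$ at $z$. This holds for bounded $z$, and hence, by tightness, uniformly and in the rescaled $L^1$ norm. It is locally uniform in $\epsilon>0$. The first two limits are convolutions of the third with an approximate identity. Take $b_n=\beta_{\epsilon_nn}\circ\pi$ with $\epsilon_n\to0$ slowly.
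\end{proof}

\section{Diffusive lengths}

Call a continuous function $\ell:G'\to[0,\infty)$ a \emph{diffusive length} if
\begin{equation}
 \ell(e)=0,\quad \ell(\gamma^{-1})=\ell(\gamma),\quad \ell(\gamma\gamma')\leq\ell(\gamma)+\ell(\gamma'),\quad \E\ell(\gamma_k)^2\leq k\ \ (k\geq1).
\end{equation}
It is also regarded as a function on $\tG\times\Z$. The constants in this section do not depend on $\ell$.

\begin{lemma}\label{density_lemma}
For $\epsilon>0$ and $(g,t)\in G'$ there is $\sigma\in G$ with $d(\sigma,g)\leq\epsilon$ and $\ell(\sigma,t)\ll_\epsilon1+|(g,t)|$.
\end{lemma}

\begin{proof}
A given point of $G'$ is approximated by a word in $\supp\mu'$ and its inverses. By Markov's inequality, any fixed neighborhood of a letter contains a point at which $\ell=O(1)$. This proves the lemma on compact sets.

Let $\mathcal S$ be the set of $z\in N'_\infty$ with the following property. For each neighborhood of $(z,1)$ in $N'\times K$ there is $C$ such that, for all $r\geq C$ and all $\ell$, the neighborhood contains $(\Delta_{1/r}\pi(\sigma),\theta(\sigma))$ for some $\sigma\in G'$ with $\ell(\sigma)\leq Cr$. By (\ref{cocycle}), $\mathcal S$ is a subgroup, and it is invariant under dilations. By Lemma \ref{clt_lemma} at time $\lfloor r^2\rfloor$ and Markov's inequality, it contains the support of $Z_1$. This support has interior in $N_\infty\exp\chi$, so $\mathcal S=N'_\infty$.

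Cover the sphere $\|z\|=1$ by finitely many small neighborhoods. It follows that whenever $|\gamma|\geq C$ there is $\sigma\in G'$ with $\ell(\sigma)\leq C|\gamma|$ and
\begin{equation}
 |\sigma^{-1}\gamma|=\|\pi(\sigma)^{-1}\pi(\gamma)\|\leq\tfrac12|\gamma| .
\end{equation}
Iterating reduces to the compact case, and the lengths form a geometric series.
\end{proof}

\begin{lemma}\label{sk_lemma}
Let $1\leq i\leq\infty$, let $Q\subset G_i$ be compact and let $0<\epsilon<1$. Each point of $Q$ is within $\epsilon$ of some $\sigma\in G_i$ with $\ell(\sigma)\leq C(Q,\epsilon)$. If $i=\infty$, one may take $C(Q,\epsilon)\ll_{Q,a}\epsilon^{-a}$ for every $a>0$.
\end{lemma}

\begin{proof}
An element of $G_i$ is a product of $i$-fold commutators and their inverses. Approximating the entries by Lemma \ref{density_lemma}, and using compactness, gives the first claim.

For the second it suffices to take for $Q$ the unit ball of $G_\infty$. Let $F(\epsilon)$ be the best constant. Let $\eta$ be small and $\epsilon\leq\eta^2$. After an approximation of length $F(\epsilon)$, it remains to approximate $\exp\xi$ with $\xi\in\fg_\infty$, $|\xi|\ll\epsilon$. Since $[\fg,\fg_\infty]=\fg_\infty$,
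\begin{equation}
 \xi=\sum_{j\leq\dim\fg}[a_j,\xi_j],\qquad a_j\in\fg,\ |a_j|=\eta,\qquad \xi_j\in\fg_\infty,\ |\xi_j|\ll\epsilon/\eta .
\end{equation}
Approximate $\exp a_j$ within $\eta^2$ at length $O_\eta(1)$, and $\exp\xi_j$ within $\epsilon$ at length $F(\epsilon)$. The product of the commutators of the approximations lies in $G_\infty$, and is within $O(\eta\epsilon)$ of $\exp\xi$. Thus
\begin{equation}
 F(C_0\eta\epsilon)\leq C_0F(\epsilon)+O_\eta(1),
\end{equation}
with $C_0\geq2$ independent of $\eta$. Iteration gives the exponent $a=\log C_0/\log(1/C_0\eta)$, which tends to 0 with $\eta$.
\end{proof}

\section{The asymptotic stabilizer}\label{stabilizer_section}

Fix a probability density $\varphi\in C_c(G)$. In this section the variable objects are sequences, whose index is suppressed, and sequences which eventually agree are identified. The ring of bounded real sequences is $\cO$. A statement made for all points of a variable set refers to all sequences of such points. Choosing the worst point at each index shows that it is then uniform.

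Let $m\to\infty$, $m=o(T)$ and $1\leq r\leq m^{O(1)}$. Let $\nu\neq0$ be a finite positive measure on $G'$, and put
\begin{equation}
 u=\nu*\varphi,\qquad \ell(\gamma)=\|\delta_\gamma*u-u\|_2/\|u\|_2 .
\end{equation}
Assume throughout that
\begin{equation}\label{hypothesis}
 \E\ell(\gamma_k)^2\ll k/T\quad(k\geq1),\qquad \supp\nu\subset\{|\gamma|\leq r\sqrt m\}.
\end{equation}
Thus $c\sqrt T\ell$ is a diffusive length. A fixed $\psi\in C_c(G)$ is dominated by a finite sum of right translates of $\varphi$, so
\begin{equation}\label{domination}
 \|\nu*\psi\|_2\ll_\psi\|u\|_2 .
\end{equation}

Let $\Sigma$ be the group of sequences $g$ in $\tG$ with $\ell(g)\to0$. Let $\Sigma^+$ be the group of those with $\ell(g,t)\to0$ for some integer sequence $t$. Then $[\Sigma^+,\Sigma^+]\subset\Sigma\subset\Sigma^+$. A probability measure $\alpha$ is \emph{carried by} $\Sigma$ if $\ell\to0$ uniformly on its support. In this case $\|\alpha*u-u\|_2=o(\|u\|_2)$.

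Let $\tilde X\in\fu^M$ be a lift of $X$. Let $\bb$ be the Lie algebra over $\cO$ generated by $\sqrt m\,\fu$ and $m\tilde X$. It is a finitely generated $\cO$-module, stable under $\Ad$ of bounded sequences in $L$. By the definition of the filtration, its image in $\fn$ consists of the sequences $\xi$ with $\|(\xi,t)\|\ll\sqrt m$ for some $t$. Let $\mathcal X$ be the projection of $\supp\nu$ to $G$. By Lemma \ref{structure_lemma}(iii), each $x\in\mathcal X$ has a lift to $\tG$ of the form
\begin{equation}\label{lift}
 x=\exp(\xi_x)k_x,\qquad \xi_x\in r^C\bb,\quad k_x\in M .
\end{equation}

\subsection{Algebraic properties}

\begin{lemma}\label{basic_lemma}
The following hold.
\begin{enumerate}
\item[i.] Each bounded sequence in $G_i$ is $\sigma\iota$ with $\sigma\in\Sigma$ and $\iota\to e$ in $G_i$.
\item[ii.] $\Sigma$ contains the bounded sequences in $G_\infty$, and so all sequences in $S$.
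\item[iii.] For $\xi\in\bb$ one has $\exp\xi=\tau\iota$ with $\tau\in\Sigma^+$ and $\iota$ bounded in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Lemma \ref{sk_lemma} with $\epsilon\to0$ slowly.

By (\ref{lift}), $\Ad x^{-1}$ has norm at most $m^{O(1)}$ on $\mathcal X$. Hence if $A$ is large and $d(g,e)\leq m^{-A}$, then $x^{-1}gx\to e$ uniformly on $\mathcal X$, and $g\in\Sigma$ by (\ref{domination}). Part (ii) follows from Lemma \ref{sk_lemma} with $\epsilon=m^{-A}$ and $a<1/(2A)$.

For (iii), Lemma \ref{density_lemma} gives $(\tau,t)$ with $\ell(\tau,t)\ll\sqrt{m/T}$ such that $\tau^{-1}\exp\xi$ has bounded image in $N\rtimes K$. After multiplying $\tau$ by elements of $\Lambda$, the sequence $\tau^{-1}\exp\xi$ is bounded in $L$. Since $L=G_\infty H$, it is a product of bounded sequences in $G_\infty$ and $H$. The first is absorbed in $\tau$ by (ii).
\end{proof}

Let $\bv$ be the set of sequences $\xi$ in $\fu$ such that $\exp(t\xi)\in\Sigma$ for all $t\in\cO$.

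\begin{lemma}\label{algebra_lemma}
The set $\bv$ is a Lie algebra over $\cO$. It is stable under $\ad\bb$, and under $\Ad$ of bounded sequences in $L$. If $g\in\Sigma$ and $[g,\iota]\in\Sigma$ for all bounded $\iota$ in $H$, then $(\Ad g-1)\bb\subset\bv$.
\end{lemma}

\begin{proof}
Let $\mathsf F$ be the free nilpotent Lie group, of the same step as $U$, on generators $e_1,\dots,e_q$. Sequences $\xi_1,\dots,\xi_q$ in $\fu$ define homomorphisms $h:\mathsf F\to U$ with $e_j\mapsto\xi_j$. Suppose that finitely many curves through the identity span the abelianization of $\mathsf F$. The subgroup that they generate is arcwise connected, hence a Lie subgroup, hence all of $\mathsf F$. By Baire's theorem, each compact subset of $\mathsf F$ consists of words of bounded length in bounded parts of the curves. Thus, if $h$ maps bounded sequences on the curves into $\Sigma$, it maps all bounded sequences in $\mathsf F$ into $\Sigma$.

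Applied to the curves $\exp(te_1)$ and $\exp(te_2)$, this shows that $\bv$ is a Lie algebra. Applied to $\exp\sum t^je_j$, it shows that
\begin{equation}\label{curve}
 \exp\sum_{j=1}^qt^j\xi_j\in\Sigma\ \text{ for all }t\in\cO\quad\Longrightarrow\quad\xi_1\in\bv .
\end{equation}

Since $\Sigma^+$ normalizes $\Sigma$, it preserves $\bv$. By Lemma \ref{structure_lemma}(i) the span of $\Ad(L)$ has a basis in $\Ad(\tG)$. Approximating this basis by Lemma \ref{basic_lemma}(i) shows that $\Ad$ of a bounded sequence in $L$ is an $\cO$-linear combination of elements of $\Ad(\Sigma)$. So it preserves $\bv$. By Lemma \ref{basic_lemma}(iii), $\bv$ is then stable under the unipotent operators $\Ad\exp\xi$, $\xi\in\bb$, and hence under their logarithms.

For the last claim let $\xi\in\bb$, $t\in\cO$, and write $\exp(t\xi)=\tau\iota$ as in Lemma \ref{basic_lemma}(iii). Then
\begin{equation}
 \exp(t\Ad(g)\xi)\exp(-t\xi)=[g,\tau\iota]=[g,\tau]\cdot\tau[g,\iota]\tau^{-1}\in\Sigma .
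\end{equation}
The logarithm of the left side is a polynomial in $t$ with linear coefficient $(\Ad g-1)\xi$. Apply (\ref{curve}).
\end{proof}

\begin{lemma}\label{power_lemma}
Let $2\leq i\leq\infty$. The bounded sequences in $\fq_i$ have an $\cO$-basis of elements $a$ such that $\exp(ka)\in\Sigma$ for all integers $k=O(\sqrt m)$. Consequently, if $\Sigma$ contains the bounded sequences in $G_i$, then $\sqrt m\,\fq_i\subset\bv$.
\end{lemma}

\begin{proof}
The group $S$ commutes with $H$, so $\sqrt m\,[\fs,\fu]\subset\bv$ by Lemma \ref{algebra_lemma}. The ideal $\mathbf i$ of $\bb$ generated by this space also lies in $\bv$.

By Lemma \ref{sk_lemma} there are bounded $\sigma=\exp(a)s$, with $a\in\fq_i$, $s\in S$ and $\ell(\sigma)\ll T^{-1/2}$, such that the $a$ stay close to a fixed basis. For $0\leq k\ll\sqrt m$,
\begin{equation}
 \prod_{l=0}^{k-1}\exp\left(\Ad(s^l)a\right)=\sigma^ks^{-k}\in\Sigma .
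\end{equation}
For each $j$, the logarithm of the product contains $O(k^j)$ brackets of length $j$, with bounded coefficients. Since $\Ad(s^l)a-a$ is a bounded element of $[\fs,\fu]$, the logarithm lies in $ka+\mathbf i$. As $ka\in\bb$, it follows that $\exp(ka)\in\Sigma$. For the last claim, split a real multiple of $a$ into its integer and fractional parts.
\end{proof}

The next estimate holds at any distance from the origin.

\begin{lemma}\label{graded_lemma}
There is a probability measure $\alpha$ carried by $\Sigma$ such that $\|\alpha*\delta_x*\varphi\|_\infty\ll m^{-D_0/2}$ for all $x\in G$.
\end{lemma}

\begin{proof}
Let $\mathbf c_0$ and $\mathbf c_1$ be the $\cO$-spans of $\sqrt mE_1^K$ and $\sqrt mE_1^\perp$. For $i\geq2$ let $\mathbf c_i$ be the $\cO$-span, in $E_i$, of the $i$-fold brackets of $\sqrt mE_1$ and $m\bar X$. Each $\mathbf c_i$ is spanned by the edges of a box $B_i$ whose sides are at least $\sqrt m$. By the definition of $D_0$, the product of the volumes of the $B_i$ is of order $m^{D_0/2}$.

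Let $U_i$ be the lower central series of $U$. For $i\geq1$ let $\Gamma_i$ be the group of images in $E_i$ of those sequences of $\Sigma$ which lie in $U_i$. The first step is to show that each element of $\mathbf c_i$ is at bounded distance from $\Gamma_i$.

By Lemmas \ref{structure_lemma}(ii), \ref{basic_lemma}(ii) and \ref{power_lemma}, $\sqrt m\,[\fm,\fu]\subset\bv$. Thus $\mathbf c_1\subset\Gamma_1$. Since $\bv$ is stable under $\ad\bb$, the group $\Gamma_i$ contains the $\cO$-multiples of every bracket with an entry in $\mathbf c_1$. It remains to treat, for $i\geq2$, the brackets with all entries in $\mathbf f=\mathbf c_0+\cO m\bar X$.

Let $\varpi:L\to E_1^K$ be the natural homomorphism, and put $\Phi=\mathbf f\cap\varpi(\Sigma^+\cap H)$. Lemma \ref{basic_lemma}(iii), applied to $M$-fixed $\xi$, shows that each element of $\mathbf f$ is at bounded distance from $\Phi$. By Lemma \ref{basic_lemma}(i), (ii) and $L=G_\infty H$, the group $\Phi$ contains an $\cO$-basis of the bounded sequences in $E_1^K$. As $\T$ is central in $H$, taking group commutators shows that $i$-fold brackets of elements of $\Phi$ lie in $\Gamma_i$.

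Now use induction on the number of unbounded entries of a bracket. If there are none, the bracket is bounded. Otherwise expand the bounded entries in the basis, and move the coefficients to an unbounded entry. Then write each unbounded entry as an element of $\Phi$ plus a bounded sequence, and expand. One term has all entries in $\Phi$, and the others have fewer unbounded entries. This completes the first step. The errors, which come from Lemma \ref{density_lemma}, are uniformly bounded over $B_i$.

Hence for $i\geq1$ there are finite sets $A_i\subset U_i\cap\tG$ on which $\ell\to0$, with $|A_i|\gg\operatorname{vol}B_i$, whose images in $E_i$ are 1-separated. The image of $A_1$ lies in $E_1^\perp$. Lemma \ref{density_lemma} gives a similar set $A_0\subset\tG$ with $\varpi(A_0)$ separated. Let $\alpha$ be the law of $\sigma=\cdots\sigma_2\sigma_1\sigma_0$, where the $\sigma_i$ are independent and uniform in $A_i$.

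Suppose that $\sigma x\in yQ$, with $Q$ a fixed compact set. Projecting to $E_1^K$ leaves $O(1)$ choices for $\sigma_0$. Given $\sigma_0,\dots,\sigma_{i-1}$, projecting $\pi(\sigma x)$ to $N/\exp\fn_{i+1}$ leaves $O(1)$ choices for $\sigma_i$, because $E_i$ is central there. Thus $\alpha(yQx^{-1})\ll m^{-D_0/2}$ for all $x$ and $y$.
\end{proof}

\subsection{From density to invariance}
For $\iota\in\tG$ and $x\in\mathcal X$, (\ref{lift}) gives
\begin{equation}\label{exchange}
 \iota x=[\iota,\exp\xi_x]\cdot x\cdot k_x^{-1}\iota k_x .
\end{equation}
Let $\bw$ be an ideal of $\bb$, let $\iota$ be bounded and let $\epsilon\in\cO$. By the Baker--Campbell--Hausdorff formula there is a constant $C_1$ such that
\begin{equation}\label{commutator}
 (\Ad\iota-1)\bb\subset\epsilon\bw\quad\Longrightarrow\quad[\iota,\exp\xi_x]\in\exp\left(\epsilon r^{C_1}\bw\right).
\end{equation}

\begin{lemma}\label{averaging_lemma}
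Let $\bw\subset\bv$ be a finitely generated $\cO$-module and let $\iota\to e$ in $\tG$. If $[\iota,\exp\xi_x]\in\exp\bw$ for all $x\in\mathcal X$, then $\iota\in\Sigma$.
\end{lemma}

\begin{proof}
Let $h:\mathsf F\to U\cap\tG$ be the homomorphism defined by generators of $\bw$. The commutators lie in $h(Q)$ for a fixed compact set $Q\ni e$ in $\mathsf F$. Given $\epsilon>0$, a large dilate $B$ of a ball in $\mathsf F$ has the property that the set $B^\partial=BQ\setminus\bigcap_{w\in Q}Bw$ has measure at most $\epsilon|B|$. Let $\beta$ and $\beta^\partial$ be the images under $h$ of $1_B/|B|$ and $1_{B^\partial}/|B|$. Then $|\beta*\delta_w-\beta|\leq\beta^\partial$ for $w\in h(Q)$.

By (\ref{exchange}) and the uniform continuity of $\varphi$, there is a fixed $\psi\in C_c(G)$ such that
\begin{equation}
 |\beta*\delta_\iota*\delta_x*\varphi-\beta*\delta_x*\varphi|\leq\left(\beta^\partial+o(1)\beta\right)*\delta_x*\psi\qquad(x\in\mathcal X).
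\end{equation}
Integrating against $\nu$ and using (\ref{domination}) gives
\begin{equation}
 \|\beta*\delta_\iota*u-\beta*u\|_2\ll(\epsilon+o(1))\|u\|_2 .
\end{equation}
By Lemma \ref{algebra_lemma}, both $\beta$ and $\delta_{\iota^{-1}}*\beta*\delta_\iota$ are carried by $\Sigma$. Hence $\ell(\iota)\ll\epsilon+o(1)$.
\end{proof}

Let $\bw_1$ be the ideal of $\bb$ generated by the spaces $(\Ad g-1)\bb$, for constant $g\in\tG$. It is a finitely generated $\cO$-module, and $(\Ad\iota-1)\bb\subset d(\iota,e)\bw_1$ for bounded $\iota$ in $\tG$.

\begin{lemma}\label{induction_lemma}
If $r=m^{o(1)}$, then $\bw_1\subset\bv$.
\end{lemma}

\begin{proof}
It is first shown, by descending induction on $i\geq2$, that $\Sigma$ contains the bounded sequences in $G_i$. For large $i$ this is Lemma \ref{basic_lemma}(ii). Assume it for $i+1$, so that $\sqrt m\,\fq_{i+1}\subset\bv$.

Let $a$ belong to the basis of $\fq_i$ in Lemma \ref{power_lemma}. Put $k=\lceil r^{C_1}\rceil$ and $g=\exp(ka)\in\Sigma$. For bounded $\iota$ in $L$, the logarithm of $[g,\iota]$ lies in $\fq_{i+1}$ and has size $k^{O(1)}=m^{o(1)}$. Thus $[g,\iota]\in\Sigma$, and Lemma \ref{algebra_lemma} gives
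\begin{equation}
 \left(e^{k\ad a}-1\right)\bb\subset\bv .
\end{equation}
The operator $k\ad a$ is the product of $e^{k\ad a}-1$ and a fixed polynomial in $k\ad a$, and $ka\in\bb$. Therefore $k[a,\bb]\subset\bv$. It follows that $r^{C_1}\bw\subset\bv$, where $\bw$ is the ideal of $\bb$ generated by $[\fq_i,\bb]$. By (\ref{commutator}) and Lemma \ref{averaging_lemma}, $\Sigma$ contains every sequence in $\exp\fq_i$ which tends to $e$. Since $G_i=\exp(\fq_i)\rtimes S$, Lemma \ref{basic_lemma}(i), (ii) completes the induction.

Now let $g\in\Sigma$ be bounded. Its commutators with bounded sequences in $L$ are bounded in $G_2$. Hence $(\Ad g-1)\bb\subset\bv$ by Lemma \ref{algebra_lemma}. By Lemma \ref{basic_lemma}(i), the $\cO$-span of these operators contains $\Ad g-1$ for every constant $g\in\tG$.
\end{proof}

\begin{lemma}\label{invariance_lemma}
The following hold.
\begin{enumerate}
\item[i.] If $r=m^{o(1)}$, there is a probability measure $\alpha$ carried by $\Sigma$ such that $\|\alpha*\delta_x*\varphi\|_\infty\ll r^Cm^{-D/2}$ for $x\in\mathcal X$.
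\item[ii.] If $|\gamma|\ll\sqrt T$ on $\supp\nu$, then $\ell(g)\to0$ for every sequence $g$ in $G$ with $|g|=o(\sqrt T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be defined by generators of $\bw_1$, and let $\beta$ be the image under $h$ of the uniform measure on the unit ball of $\mathsf F$. Let $Q$ be a small ball about $e$ in $\tG$. By (\ref{exchange}) and (\ref{commutator}),
\begin{equation}
 \beta*\delta_\iota*\delta_x*\varphi\ll r^C\,\beta'*\delta_x*\psi\qquad(\iota\in Q,\ x\in\mathcal X).
\end{equation}
Here $\psi\in C_c(G)$ is fixed, and $\beta'$ is the image of the uniform measure on a ball of radius $O(r^{C})$.

The set $\{|g|\leq\sqrt m\}\subset G$ has measure of order $m^{D/2}$. So Lemma \ref{density_lemma} gives a 1-separated set of $\gg m^{D/2}$ points of $G$ on which $\ell\to0$. Let $\alpha_0$ be uniform on this set, and put
\begin{equation}
 \alpha=\alpha_0*\frac1{|Q|}\int_Q\delta_{\iota^{-1}}*\beta*\delta_\iota\,d\iota .
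\end{equation}
This is carried by $\Sigma$, by Lemmas \ref{algebra_lemma} and \ref{induction_lemma}. Moreover
\begin{equation}
 \|\alpha*\delta_x*\varphi\|_\infty\ll r^C\|\alpha_0*1_Q\|_\infty\|\beta'*\delta_x*\psi\|_1\ll r^Cm^{-\frac D2}.
\end{equation}

In (ii), any $m\to\infty$ with $m=o(T)$ is admissible, with $r\asymp\sqrt{T/m}$, and $\Sigma$ does not depend on the choice. Given $\iota\to e$, let $T/m\to\infty$ so slowly that $r=m^{o(1)}$ and $d(\iota,e)r^{C_1}=O(1)$. Then $\iota\in\Sigma$, by (\ref{commutator}) and Lemmas \ref{averaging_lemma} and \ref{induction_lemma}. The claim follows from Lemma \ref{density_lemma} with $\epsilon\to0$ slowly.
\end{proof}

\section{Estimates of concentration}

Start the walk at any point of $G'$, multiply by the increments on the left, and kill it when it is outside $\{|\gamma|\leq R\sqrt n\}$. Let $\nu_k$ be its law after $k$ steps, and put
\begin{equation}
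 u_k=\nu_k*\varphi,\qquad I(k)=\|u_k\|_2^2 .
\end{equation}
Since $0\leq u_{k+1}\leq\mu'*u_k$, the function $I$ is non-increasing. The $u_k$ live on distinct time slices. Hence $u=\sum_{a\leq k<a+T}u_k$ satisfies the energy inequality
\begin{align}\label{energy}
 \E\|\delta_{\gamma_l}*u-u\|_2^2&=2\|u\|_2^2-2\langle\mu'^{*l}*u,u\rangle\\
 \notag&\leq2\|u\|_2^2-2\sum_{a+l\leq k<a+T}I(k)\leq2lI(a).
\end{align}
In particular the first condition of (\ref{hypothesis}) holds whenever $I(a+T)\gg I(a)$. In that case, for any $\alpha$ carried by $\Sigma$,
\begin{equation}\label{nash}
 I(a)\ll\frac1T\|u\|_2^2\ll\frac1T\langle\alpha*u,u\rangle\leq\sup_{x\in\mathcal X}\|\alpha*\delta_x*\varphi\|_\infty .
\end{equation}

\begin{lemma}\label{nash_lemma}
Fix $B$. For $1\leq R\ll n^B$, uniformly in the starting point,
\begin{equation}
 I(n)\ll\min\left(R^Cn^{-\frac D2},\ n^{-\frac{D_0}2}\right).
\end{equation}
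\end{lemma}

\begin{proof}
There is a constant $A$ such that $I(a+T)\leq\frac12I(a)$ in each of the cases
\begin{align}
\label{case_one}&I(a)=\lambda n^{-\frac D2},\qquad \lambda\geq(2R)^A,\qquad T=\lceil n\lambda^{-1/A}\rceil,\\
\label{case_two}&I(a)\geq AT^{-\frac{D_0}2},\qquad T\geq\max(A,\sqrt n).
\end{align}
Otherwise there is a sequence of counterexamples to one of them, with $A\to\infty$.

In case (\ref{case_one}), $\lambda\to\infty$ and $\lambda\ll n^{D/2}$, while $R$ and $n/T$ are $\lambda^{o(1)}$. Take $m=T/\log\lambda$ and $r=R\sqrt{n/m}$. Then $r=\lambda^{o(1)}=m^{o(1)}$. Lemma \ref{invariance_lemma}(i) and (\ref{nash}) give $\lambda\ll\lambda^{o(1)}$, a contradiction.

In case (\ref{case_two}), choose $m=o(T)$ with $m\geq\sqrt T$ and $I(a)m^{D_0/2}\to\infty$. Then (\ref{hypothesis}) holds with $r=m^{O(1)}$, and Lemma \ref{graded_lemma} contradicts (\ref{nash}).

Start from $I(0)=O(1)$ and add the times needed to halve $I$. There are $O(\log n)$ halvings. By (\ref{case_one}), the level $C(2R)^An^{-D/2}$ is reached in time $n/2+O(\log n)$ if $C$ is large, since the main terms form a geometric series. By (\ref{case_two}), the level $Cn^{-D_0/2}$ is reached in time $n/2+O(\sqrt n\log n)$.
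\end{proof}

\begin{lemma}\label{upper_lemma}
Suppose that $\mu$ has a finite moment of order $2+\kappa$. Fix $R\geq1$ and a compact set $Q\subset G$. Then
\begin{equation}
 \Prob(\Pi_nx\in yQ)\ll n^{-\frac D2}\qquad(x\in\Omega_n(R),\ y\in G).
\end{equation}
For each $\epsilon>0$ there is $R'$ such that the probability is at most $\epsilon n^{-D/2}$ when $y\notin\Omega_n(R')$ and $n$ is large.
\end{lemma}

\begin{proof}
First consider $l\asymp n$ steps from any point of $G'$. For $1\leq W\ll n^B$, the probability of staying in $\{|\gamma|\leq W\sqrt n\}$ and ending in a given left translate $yQ$ is
\begin{equation}\label{killed_bound}
 \ll\min\left(W^Cn^{-\frac D2},\ n^{-\frac{D_0}2}\right).
\end{equation}
To see this, run half of the steps forward from the starting point, and the other half backward from $y$. The second walk has law $\check\mu$, is independent of the first, and on this event stays in $\{|\gamma|\leq CW\sqrt n\}$. The endpoints $z,z'$ satisfy $z\in z'Q$. For a suitable $\varphi$ the indicator of this condition is $\ll\langle\delta_z*\varphi,\delta_{z'}*\varphi\rangle$. Now apply Cauchy--Schwarz and Lemma \ref{nash_lemma} for $\mu$ and $\check\mu$.

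Split the $n$ increments into two halves. Let $\omega$ be the largest size of a product of consecutive increments within one half. Start at $(x,t)$ with $|(x,t)|\leq R\sqrt n$. The whole path then has size $O(\omega+R\sqrt n)$. Hence for $W\geq R$, conditionally on either half, the probability that $\Pi_nx\in yQ$ and $\omega\leq W\sqrt n$ is bounded by (\ref{killed_bound}). There are four contributions.

The probability that an increment exceeds $n^{D+1}$ is $o(n^{-D/2})$. Outside this event $\omega\ll n^B$, by (\ref{triangle}).

The probability that a given half contains an increment exceeding $\sqrt n$ is $o(n^{-\kappa/2})$, by the moment hypothesis. Conditioning on that half bounds the contribution by $o(n^{-(\kappa+D_0)/2})=o(n^{-D/2})$.

Suppose that no increment exceeds $\sqrt n$, and that $\frac12W\sqrt n<\omega\leq W\sqrt n$ with $W=2^jR$, $j\geq1$. Condition on a half which contains a product larger than $\frac12W\sqrt n$. By Lemma \ref{tail_lemma} the contribution is $\ll\exp(-W^c)W^Cn^{-D/2}$, which is summable in $j$.

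Finally, the event $\omega\leq R\sqrt n$ contributes $O(n^{-D/2})$. If $y\notin\Omega_n(R')$ with $R'$ large, then $\omega\gg R'\sqrt n$. Only the first two contributions and a tail of the sum over $j$ then remain.
\end{proof}

\section{Proof of Theorem \ref{main_theorem}}

\begin{proof}[Proof of part (i)]
By linearity assume that $f=\varphi$ is a probability density. Let $|(x,t)|\leq R\sqrt n$ and put $v=\delta_x*\varphi$. Let $0<\epsilon<\frac12$. By Lemma \ref{tail_lemma} there is $R'$ such that the walk from $(x,t)$, killed outside $\{|\gamma|\leq R'\sqrt n\}$, survives $n$ steps with probability at least $1-\epsilon$. Identifying each time slice with $G$,
\begin{equation}
 \|\mu^{*k}*v-u_k\|_1\leq\epsilon\qquad(k\leq n).
\end{equation}

For $n/2\leq k\leq n$, Lemma \ref{nash_lemma} gives $I(k)\ll n^{-D/2}$. The reverse inequality holds by Cauchy--Schwarz, since $u_k$ has mass at least $\frac12$ and support of measure $O(n^{D/2})$. By (\ref{energy}), Lemma \ref{invariance_lemma}(ii) applies to $u=\sum_{n/2\leq k<n}u_k$. With $b=b_n$ as in Lemma \ref{smoothing_lemma}, it gives $\|b*u-u\|_2=o(\|u\|_2)$. Hence for some $k$ in this range,
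\begin{equation}
 \|b*u_k-u_k\|_1\ll n^{\frac D4}\|b*u_k-u_k\|_2=o(1).
\end{equation}

Thus $\mu^{*k}*v$ is within $2\epsilon+o(1)$ of $b*\mu^{*k}*v$ in $L^1$. By Lemma \ref{smoothing_lemma} the latter may be replaced by $\mu^{*k}*b*v$. Convolving on the left by $\mu^{*(n-k)}$, and using Lemma \ref{smoothing_lemma} again,
\begin{equation}
 \|\mu^{*n}*v-p_n*v\|_1\leq\|\mu^{*n}*v-\mu^{*n}*b*v\|_1+o(1)\leq2\epsilon+o(1).
\end{equation}
The sequence of points $x$ was arbitrary, so the convergence is uniform.
\end{proof}

\begin{proof}[Proof of part (ii)]
Suppose that one of $g,h$ lies in $\Omega_n(R)$ and the other lies outside $\Omega_n(R')$. If $R'$ and $n$ are large, both integrals in (\ref{llt}) are at most $\epsilon n^{-D/2}$. For the first, this is Lemma \ref{upper_lemma} applied to $\mu$ or $\check\mu$. For the second, it follows from (\ref{triangle}) and the decay of $p$. After enlarging $R$, assume therefore that $x=h$ and $y=g^{-1}$ both lie in $\Omega_n(R)$. The integrals are the values at $y$ of $\mu^{*n}*\delta_x*\check f$ and $p_n*\delta_x*\check f$.

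By Lemma \ref{upper_lemma}, both are $O(\|f\|_\infty n^{-D/2})$ for $f$ supported in a fixed compact set. By approximation and linearity it suffices to take $\check f=\varphi*\check\psi$, where $\varphi,\psi\in C_c(G)$ are probability densities. Put
\begin{equation}
 k=\lfloor n/2\rfloor,\qquad v=\delta_x*\varphi,\qquad w=\check\mu^{*(n-k)}*\delta_y*\psi .
\end{equation}
Lemma \ref{upper_lemma} for $\check\mu$ gives $\|w\|_\infty\ll n^{-D/2}$. Part (i) and Lemma \ref{smoothing_lemma} give $\|\mu^{*k}*v-\mu^{*k}*b_n*v\|_1=o(1)$. Consequently
\begin{align}
 \mu^{*n}*\delta_x*\check f(y)=\langle\mu^{*k}*v,w\rangle&=\langle\mu^{*n}*b_n*v,\delta_y*\psi\rangle+o\big(n^{-\frac D2}\big)\\
 \notag&=\langle p_n*v,\delta_y*\psi\rangle+o\big(n^{-\frac D2}\big),
\end{align}
where the last step uses the uniform estimate of Lemma \ref{smoothing_lemma}. The final inner product is $p_n*\delta_x*\check f(y)$.
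\end{proof}

\section{Proof of Theorem \ref{example_theorem}}

The drift is chosen very close to rational directions. At suitable times, one long step then shears the walk so that a central coordinate has range $n^2$ in place of $n^{5/2}$.

\begin{proof}[Proof of Theorem \ref{example_theorem}]
Let
\begin{equation}
 W=\R[x,y]/(x^2-y^3,\ xy^2,\ y^4).
\end{equation}
This algebra has the basis $1,y,x,y^2,xy,z$, where $z=x^2=y^3$. Let $A=\R x\oplus\R y$ and $G=W^k\rtimes A$, with
\begin{equation}
 (w,a)(w',a')=(w+e^aw',\ a+a').
\end{equation}
This group has step four. For a drift in the direction $x\in A$, the basis vectors of $W$ have weights $1,2,3,3,4,5$. In the graded algebra $x^2=0$, so that $z=y^3$ has weight 4. Therefore
\begin{equation}
 D=2+18k,\qquad D_0=2+17k,\qquad \kappa=k .
\end{equation}

Let $\vartheta=\sum_{i\geq1}2^{-i!}$, with partial sums $\vartheta_j$. Put $\epsilon_j=\vartheta-\vartheta_j$ and $L_j=\lfloor\epsilon_j^{-2}\rfloor$. Let $f_1=x-\vartheta y$ and $f_2=y$ in $A$, and let $e_1,\dots,e_k$ be the units of the copies of $W$. For a small $c>0$, let $\mu$ give
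\begin{itemize}
\item mass $\frac14$ to $f_1$ and mass $\frac\vartheta4$ to $f_2$,
\item further mass $c2^{-2^l}$ to each of $\pm2^{-l}f_1$, $\pm2^{-l}f_2$, $\pm2^{-l}e_i$, for $l\geq0$,
\item further mass $cj^{-2}L_j^{-q}$ to each of $\pm L_jf_2$, for $j\geq1$,
\end{itemize}
and the remaining mass to the identity. The support contains the identity and generates a dense subgroup, so $\mu$ is aperiodic. It has a finite moment of order $q$, and its drift is $x/4$.

Let $j\to\infty$, and write $\epsilon=\epsilon_j$, $L=L_j$, $n=\lfloor\epsilon^{-2/5}\rfloor$ and $h=(0,Ly)$. Write the increments as $g_i=(c_i,a_i)$ with $c_i\in\R^k$, and set
\begin{equation}
 a=a_1+\dots+a_n,\qquad -(a_i+\dots+a_n)=s_ix+t_iy,\qquad b_i=t_i+\epsilon s_i .
\end{equation}
Then $\Pi_nh=(0,a+Ly)(w,0)$, where, with $v_i=t_i-L$,
\begin{equation}\label{coordinates}
 w=\sum_{i=1}^nc_i\left(1+s_ix+v_iy+s_iv_i\,xy+\frac{v_i^2}2\,y^2+\Big(\frac{s_i^2}2+\frac{v_i^3}6\Big)z\right).
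\end{equation}
Let $M_{\alpha\beta}=\sum_ic_is_i^\alpha b_i^\beta$.

With probability $1-o(1)$, no increment with $2^l>2\log_2n$ occurs. Note that $sf_1+s'f_2$ has $b$-coordinate $s'-\vartheta_js$, and that $2^{j!}=n^{o(1)}$. On this event the $c_i,s_i,b_i$, and the coordinates of $a$ in the basis $f_1,f_2$, are therefore rational with a fixed common denominator of size $n^{o(1)}$.

By Kolmogorov's inequality, with probability at least $0.9$ one has $s_i\ll n$, $t_i,b_i\ll\sqrt n$ and $a-nx/4\ll\sqrt n$. Given the $a_i$, the $c_i$ are independent, symmetric and bounded. By Chebyshev's inequality, with probability at least $\frac12$ all of the above holds together with
\begin{equation}
 M_{\alpha\beta}\ll n^{\frac{1+2\alpha+\beta}2}\quad(\alpha+\beta\leq2),\qquad \sum_ic_it_i^3\ll n^2 .
\end{equation}
On this event the list $(a,M_{00},M_{10},M_{01},M_{11},M_{02})$ takes at most $n^{1+13k/2+o(1)}$ values.

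Fix one such value, and substitute $t_i=b_i-\epsilon s_i$ in (\ref{coordinates}). The coordinates of $w$ along $1,x,y$ are determined. Those along $xy$ and $y^2$ are determined up to $O(\epsilon|M_{20}|)=O(1)$. The coordinate along $z$ is a constant plus
\begin{equation}
 \frac12\left(1-L\epsilon^2\right)M_{20}+\frac16\sum_ic_it_i^3=O(n^2).
\end{equation}
Hence, with probability at least $\frac12$, $\Pi_nh$ lies in a union of $n^{1+17k/2+o(1)}=n^{D_0/2+o(1)}$ left translates of $Q$. Since $\mu(\{h\})\geq n^{-5q-o(1)}$,
\begin{equation}
 \sup_g\mu^{*(n+1)}(gQ)\geq\mu(\{h\})\,n^{-\frac{D_0}2-o(1)}\geq n^{-\frac D2+\frac k2-5q-o(1)} .
\end{equation}
As $k>10q$, the theorem follows.
\end{proof}

\end{document}
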